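# Delay-Independence of Multimessage Multicast Networks with Zero-Delay Nodes: A Criterion, the Optimal Gain, and Undecidability

Claude

*Autonomous unpublished manuscript*

**Abstract.** A network is delay-independent if its achievable rates are unchanged when nodes may use the symbol received in a time slot for their transmission in that slot. Fong identified three classes of delay-independent multimessage multicast networks (MMNs) and proposed classifying further networks. We prove a criterion that contains all three classes and applies to arbitrary noisy subchannels and arbitrary message demands. For a general deterministic network with $\alpha$ phases per slot, we show that zero delay multiplies the rates by at most $\alpha$, and that this factor is optimal. We then show that a complete effective classification is impossible. Delay-independence is undecidable for deterministic networks with four nodes, one source and one destination, and no algorithm estimates the capacity of such a network to within one bit. With three nodes the capacity is computable. The same construction shows that the capacity region of the two-user deterministic interference channel is uncomputable.

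## I. Introduction

In an MMN, every destination must recover the messages of all the sources. The classical model makes each node wait one slot before using a received symbol. Fong and Yeung [2] removed this restriction for nodes that receive before they transmit within a slot. The rates achievable in their model form the *capacity region* $\mathcal C$, and the classical rates form the *positive-delay region* $\mathcal C_+$. The network is *delay-independent* if $\mathcal C=\mathcal C_+$, and *delay-dependent* otherwise.

Fong [1] studied three classes of delay-independent MMNs: deterministic networks dominated by product distributions, networks of independent discrete memoryless channels (DMCs), and wireless erasure networks. In all three, the classical cut-set bound is tight. We ask what holds beyond these classes, and whether the classification can be completed.

### A. A Motivating Example

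A source sends $X_0\in\{1,\dots,16\}$, and a relay hears $X_0$ and sends $X_1$. The destination hears $X_0$ if $X_1=X_0$, and an erasure otherwise. A zero-delay relay achieves 4 bits per slot by copying. Section IV shows that the classical cut-set bound is at most 3 bits. Thus a deterministic network can be delay-dependent. An earlier, noisy example of this effect is due to El Gamal, Hassanpour and Mammen [6].

The example contradicts [1, Lemma 4], which asserts the classical cut-set bound for every deterministic MMN. The proof of that lemma treats a zero-delay code as a code for a one-phase network, where its delay profile is not feasible. The conclusions of [1, Theorem 3] remain true, and Section V proves them by another route.

### B. Main Contribution

1. **The optimal gain (Theorem 1).** Every deterministic network satisfies $\mathcal C\subseteq\alpha\,\mathcal C_+$, and the factor cannot be lowered for any $\alpha$.
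2. **A criterion (Theorem 2).** A network of independent subchannels is delay-independent, for every demand, if its delay graph is acyclic. This covers the three classes of [1] and does not require a tight cut-set bound.
3. **Undecidability (Theorem 3).** Neither the delay-independent nor the delay-dependent deterministic networks can be listed by an algorithm. The capacity of a deterministic network with one source and one destination is computable for three nodes and uncomputable for four.

Effros [4] showed that the amount of *positive* delay does not affect capacity. Fong [3] proved the cut-set bound for independent channels with zero-delay edges, and deduced delay-independence for independent DMCs and Gaussian channels. Our proof of Theorem 2 uses the stacking idea of Koetter, Effros and Médard [5] and of [4].

Avestimehr, Diggavi and Tse [7] gave inner and outer bounds for general deterministic relay networks. Exact questions about network codes and entropy cones were proved undecidable by Li [12], Kühne and Yashfe [13], and Yashfe [14]. Those results involve unboundedly many nodes or variables and do not exclude numerical approximation. Uncomputability of capacity was known for channels with memory [15]. Agarwal [16] asked whether it occurs in memoryless networks, a question connected with Körner's problem on single-letter formulas [17]. Theorem 3 and Corollary 2 show that it does. Our starting point is the undecidability theorem for subgroup tests of Bowen, Chapman, Lubotzky and Vidick [10], [11]. The reduction from those tests to networks is new.

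### C. Paper Outline

Sections II and III fix the notation and the model. Sections IV, V and VI prove Theorems 1, 2 and 3. Section VII concludes, and three lemmas are proved in the appendices.

## II. Notation

Logarithms are to base 2, and $[n]=\{1,\dots,n\}$. The Hamming distance between binary arrays is $d(\cdot,\cdot)$. Bold letters denote sequences of length $n$, and functions of a symbol act on sequences slot by slot. An *isometry* of $\mathbb F_2^n$ is a map $\mathbf u\mapsto\mathbf u\circ\pi+\boldsymbol\gamma$, where $\pi$ permutes $[n]$ and $\boldsymbol\gamma\in\mathbb F_2^n$. A set is *enumerable* if some algorithm lists exactly its members.

We use Marton's coupling inequality [18]: a random $U\in\mathbb F_2^n$ can be coupled with a uniform $Z\in\mathbb F_2^n$ so that
$$\mathbb E\,d(U,Z)\le\sqrt{n\,(n-H(U))}.\tag{1}$$

## III. Discrete Memoryless MMN with Zero-Delay Nodes

We use the model of [1], [2].

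**Definition 1.** A *network* has a finite node set $\mathcal I$, finite input and output alphabets at each node, and two partitions $(\mathcal S_1,\dots,\mathcal S_\alpha)$ and $(\mathcal G_1,\dots,\mathcal G_\alpha)$ of $\mathcal I$. Write $\mathcal S^h=\mathcal S_1\cup\dots\cup\mathcal S_h$, and define $\mathcal G^h$ likewise. Each slot has $\alpha$ phases. In phase $h$ the nodes of $\mathcal S_h$ transmit, and then the nodes of $\mathcal G_h$ receive according to a memoryless law
$$q^{(h)}(y_{\mathcal G_h}\mid x_{\mathcal S^h},y_{\mathcal G^{h-1}}).$$
Define $h_i$ and $m_i$ by $i\in\mathcal S_{h_i}\cap\mathcal G_{m_i}$. Node $i$ is *instantaneous* if $h_i>m_i$. The network is *deterministic* if each output $Y_j$ is a function $f_j$ of $X_{\mathcal S^{m_j}}$.

**Definition 2.** A *demand* is a finite list of independent uniform messages, each with one source and a set of destinations. It is *multicast* if all messages have the same destinations. In a *positive-delay code*, the input $X_{i,t}$ of node $i$ in slot $t$ is a function of its messages and $Y_i^{t-1}$. In a general code, an instantaneous node may also use $Y_{i,t}$. The closed sets of rates achievable with vanishing average error probability by these two kinds of codes are $\mathcal C_+$ and $\mathcal C$.

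A *unicast* network has one message and one destination. Its two regions are intervals $[0,C_+]$ and $[0,C]$. If it is deterministic, the classical cut-set bound [7] reads
$$C_+\le\max_{p(x_{\mathcal I})}\ \min_T\ H(Y_{T^c}\mid X_{T^c}),\tag{2}$$
where $T$ contains the source but not the destination.

## IV. Inner and Outer Bounds for the Capacity Region

**Theorem 1.** *For every deterministic network and every demand,*
$$\mathcal C_+\subseteq\mathcal C\subseteq\alpha\,\mathcal C_+.$$
*For all $\alpha,M\ge2$, some deterministic unicast network with $\alpha$ phases and $\alpha+1$ nodes has*
$$C=\log M,\qquad C_+\le\frac{\log M}{\alpha}+\log\alpha .$$
*Hence the factor $\alpha$ is optimal.*

*Proof.* Given a code, replace each slot by $\alpha$ slots. In the $h$th of these, the nodes of $\mathcal S^h$ send their symbols for the original slot, and the other nodes send fixed symbols. The nodes of $\mathcal G_h$ keep what they hear, which is their original output. An instantaneous node $i$ hears its output in slot $m_i$ and first needs it in slot $h_i>m_i$. The new code therefore has positive delay, and its rates are divided by $\alpha$.

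For the example, take nodes $0,\dots,\alpha$, with source $0$ and destination $\alpha$. In phase $j$, node $j-1$ sends $X_{j-1}\in[M]$. Node $j$ then hears $X_0$ if $X_0=\dots=X_{j-1}$, and an erasure otherwise. The source hears nothing and the destination sends nothing. Copying without delay gives $C=\log M$.

Let $J$ be the largest $j\le\alpha$ with $X_0=\dots=X_{j-1}$, and take $T^c=\{j,\dots,\alpha\}$. If $J<j$, all outputs in $T^c$ are erased. If $J>j$, they are determined by $J$ and $X_j=X_0$. Thus
$$H(Y_{T^c}\mid X_{T^c})\le\log\alpha+\Pr\{J=j\}\log M .$$
Average over $j\in[\alpha]$ and apply (2). ∎

## V. Classes of Delay-Independent MMNs

### A. Networks Consisting of Independent Subchannels

#### 1) Problem Formulation and Main Result

A network *consists of independent subchannels* $c=1,\dots,\nu$ if its inputs and outputs are tuples $(X_{i,c})_c$ and $(Y_{j,c})_c$, and
$$q^{(h)}=\prod_c q_c^{(h)}(y_{\mathcal G_h,c}\mid x_{\mathcal S^h,c},y_{\mathcal G^{h-1},c})\quad\text{for every }h.$$
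Node $i$ *feeds* $c$ if the alphabet of $X_{i,c}$ is nontrivial, and *hears* $c$ if that of $Y_{i,c}$ is nontrivial. The *delay graph* has an arc $c\to c'$ whenever some instantaneous node hears $c$ and feeds $c'$. A loop counts as a cycle.

**Theorem 2.** *If the delay graph is acyclic, then $\mathcal C=\mathcal C_+$ for every demand.*

#### 2) Achievability

Number the subchannels so that every arc goes from a smaller to a larger index. Write each output of subchannel $c$ in slot $t$ as a function of the inputs to $c$ that precede it in that slot and of a noise variable $Z_{c,t}$. The noise variables are independent. The encoding and channel equations of a code determine all signals from the messages and the noise.

Given a code of length $n$, run $K$ copies of it in $n$ rounds of $K+\nu-1$ slots. In slot $\mu+c-1$ of round $t$, subchannel $c$ carries step $t$ of copy $\mu$.

The required input depends on the node's messages and its outputs from earlier rounds. If the node is instantaneous, it may also depend on step $t$ of subchannels $c'<c$ in the same copy. All of these outputs arrived in earlier slots, so the schedule has positive delay.

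Each copy satisfies the original equations with its own independent noise. The error probability is therefore multiplied by at most $K$, and the rates by $K/(K+\nu-1)$. Let $n\to\infty$ and then $K\to\infty$. ∎

### B. The Three Classes of Fong

**Corollary 1.** *Suppose each subchannel $c$ is fed in a single phase $h(c)$ and is heard only in phases at least $h(c)$. Then $\mathcal C=\mathcal C_+$ for every demand.*

*Proof.* An arc $c\to c'$ through node $i$ gives $h(c)\le m_i<h_i=h(c')$. ∎

This covers networks of independent DMCs, with one subchannel per edge. It covers wireless erasure networks, with one subchannel per transmitter. The erasure indicators given to the destinations in [1] are simply additional outputs of these subchannels. They may be withheld, and the erasure channels may be replaced by arbitrary broadcast channels.

A deterministic network is *dominated by product distributions* [1, Definition 12] if no quantity $H(Y_{T^c}\mid X_{T^c})$, $T\subseteq\mathcal I$, ever decreases when an input distribution is replaced by the product of its marginals. The following lemma is proved in Appendix A.

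**Lemma 1.** *In such a network there are functions $g_{ij}$ such that, given $X_j$, the output $Y_j$ and the tuple $(g_{ij}(X_i))_{i\ne j}$ determine each other. Moreover, $g_{ij}$ is constant when $h_i>m_j$.*

Node $j$ can convert between these two outputs on reception, because either it has already sent $X_j$ or $f_j$ ignores $X_j$. The network is thus equivalent to one of independent broadcast channels, and Corollary 1 applies. The multicast capacity formulas for all three classes then follow from their classical counterparts.

Linear networks with interference need a separate argument, since $Y=X_1+X_2$ does not have the form in Lemma 1.

**Proposition 1.** *Let $Y_j=\sum_iG_{ij}X_i$ over a finite field $\mathbb F$, with $G_{ij}=0$ when $h_i>m_j$. Let $G_T$ be the transfer matrix from $T$ to $T^c$. For a multicast demand, $\mathcal C=\mathcal C_+$ is the region*
$$\sum_{i\in T}R_i\le\operatorname{rank}(G_T)\log|\mathbb F|\qquad\text{whenever }T^c\text{ contains a destination}.$$

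*Proof.* The region is achievable with positive delay by [8, Theorem 1] with uniform inputs. Conversely, the messages in $T^c$ and the vectors $G_TX_{T,t}$, $t\in[n]$, determine all signals in $T^c$ in chronological order. Fano's inequality gives the bound. ∎

## VI. Undecidability of Delay-Independence

### A. Problem Formulation and Main Result

A deterministic network is specified by finite tables, so it can be the input of an algorithm.

**Theorem 3.** *The following hold for deterministic unicast networks.*

*(a) With at most three nodes, $C$ and $C_+$ can be computed to any prescribed accuracy.*

*(b) With four nodes, two phases and one instantaneous node, the delay-dependent networks are not enumerable. In particular, delay-independence is undecidable. Moreover, no algorithm estimates $C_+$, or $C$, to within one bit for all four-node networks.*

*(c) With six nodes, the delay-independent networks are not enumerable.*

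We reduce from a problem about permutations.

**Definition 3.** A *test* $\mathcal T=(\Sigma,L,\mathcal P)$ consists of a finite alphabet $\Sigma$, an integer $L\ge1$, and a nonempty set $\mathcal P$ of partitions of $\Sigma^L$. Given permutations $(\pi_g)_{g\in\Sigma}$ of a finite set $\Omega$, put $\pi_{g_1\cdots g_j}=\pi_{g_1}\circ\dots\circ\pi_{g_j}$. A point $k\in\Omega$ *passes* if the level sets of $w\mapsto\pi_w(k)$ on $\Sigma^L$ form a partition in $\mathcal P$. The *value* $\operatorname{val}(\mathcal T)$ is the supremum of the fraction of passing points, over all $\Omega$ and all permutations.

**Lemma 2.** *The tests with $\operatorname{val}(\mathcal T)<1$ are not enumerable.*

Appendix B derives this from [10], [11].

**The letters.** Fix a test. Choose $\kappa\ge1$ with $2^\kappa\ge|\Sigma|^{2L}$, and put $\ell=\kappa+2$. A *letter* $a$ consists of

- a vector $r\in\mathbb F_2^\kappa$ and two bits $z,z'$;
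- two bits $z_g,z'_g$ for each $g\in\Sigma$;
- a vector $s_w\in\mathbb F_2^{2\kappa}$ for each word $w$ of length at most $L$, including the empty word $\varnothing$.

The letter is *legal* if the level sets of $w\mapsto s_w$ on $\Sigma^L$ form a partition in $\mathcal P$. Let $\mathcal A$ be the set of legal letters. The map $\rho(a)=(r,z,z')$ takes $\mathcal A$ onto $\mathbb F_2^\ell$.

List the following pairs of Boolean functions of $a$, in this order, as $(u^{(i)},v^{(i)})$, $i\in[Q]$. Superscripts $j$ denote coordinates.

1. $(r^j,s_\varnothing^j)$ and $(r^j,s_\varnothing^{\kappa+j})$, for $j\in[\kappa]$.
2. $(z,z_g)$ and $(z',z'_g)$, for $g\in\Sigma$.
3. $(s_w^j,s_{wg}^j)$, for $|w|<L$, $g\in\Sigma$ and $j\in[2\kappa]$, in order of increasing $|w|$.
4. $(s_w^jz+z',\ s_{wg}^jz_g+z'_g)$, for the same $w,g,j$.

Fix an integer $\Lambda\ge1$ and repeat the $i$th pair $\Lambda^{Q-i}$ times. Call the resulting list $(u_p,v_p)$, $p\in[P]$, and write $u(a),v(a)\in\mathbb F_2^P$ for the two vectors.

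**The tables.** Let $b=(x_p,y_p)_{p\in[P]}$ be a collection of functions $x_p,y_p:\mathbb F_2\to\mathbb F_2$, called *tables*. From $a$ and $b$ define $\xi,\zeta,\eta\in\mathbb F_2^P$ by
$$\xi_p=x_p(u_p),\qquad\zeta_p=x_p(u_p+1),\qquad\eta_p=y_p(v_p).$$

**The network $\mathcal N(\mathcal T,\Lambda)$.** Node 1 is the source and hears nothing. Nodes 2 and 3 are relays, and node 4 is the destination. In phase 1, the nodes send $X_1\in\mathbb F_2^\ell\times\mathbb F_2^{2P}$, $X_2=a\in\mathcal A$ and $X_3=b$, and the destination hears
$$Y_4=(\rho(a),\xi,\zeta,\eta).$$
In phase 2, the destination sends $X_4\in\mathbb F_2^P$, and the relays hear
$$(Y_2,Y_3)=\begin{cases}X_1&\text{if }X_4=\xi,\\(0,0)&\text{otherwise.}\end{cases}$$
Call the slot *open* in the first case and *closed* in the second. Put $R=\ell+2P$.

**Proposition 2.** *The network $\mathcal N(\mathcal T,\Lambda)$ has $C=R$. It has $C_+=R$ for every $\Lambda$ if and only if $\operatorname{val}(\mathcal T)=1$.*

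To reach rate $R$ with positive delay, the destination must predict $\xi$. We will show that this forces each sequence $v^{(i)}$ to be a rearrangement of $u^{(i)}$, and that the rearrangements pass the test.

### B. Achievability

The source alphabet gives $C\le R$. With zero delay, the destination copies $\xi$ and every slot is open. Relay 2 forwards its $\ell$ bits through $\rho$. Relay 3 forwards its $2P$ bits through $(\zeta,\eta)$ by sending constant tables. Hence $C=R$.

Now suppose $\operatorname{val}(\mathcal T)=1$. Choose permutations of a set $\Omega$ under which at most a fraction $\epsilon$ of the points fail. Join $\pi_w(k)$ and $\pi_{w'}(k)$ whenever they are distinct, for $k\in\Omega$ and $w,w'\in\Sigma^L$. This graph has maximum degree less than $2^\kappa$, so it has a proper coloring $c:\Omega\to\mathbb F_2^\kappa$.

A *frame* consists of $n=J|\Omega|$ slots $(j,k)\in\mathbb Z_J\times\Omega$, sent in blocks $j=0,\dots,J-1$. The slot $(j,k)$ is *bad* if $k$ fails. Define
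$$\theta_0(j,k)=(j+1,k),\qquad\theta_g(j,k)=(j+1,\pi_g(k)).$$

**Relay 2** takes arbitrary data sequences $\mathbf r,\mathbf z,\mathbf z'$, which hold $\ell n$ bits. With $c(j,k)=c(k)$, it sets
$$\mathbf s_\varnothing=(\mathbf r\circ\theta_0,\ \mathbf r\circ\theta_0+c),\quad\mathbf s_{wg}=\mathbf s_w\circ\theta_g,\quad\mathbf z_g=\mathbf z\circ\theta_g,\quad\mathbf z'_g=\mathbf z'\circ\theta_g .$$
For $w\in\Sigma^L$ we have $s_w(j,k)=s_\varnothing(j+L,\pi_w(k))$, and the two halves of this vector add to $c(\pi_w(k))$. So $s_w(j,k)=s_{w'}(j,k)$ exactly when $\pi_w(k)=\pi_{w'}(k)$. The letter is therefore legal in every slot that is not bad.

Each pair satisfies
$$v_{p,t}=u_{p,\theta(t)}+\gamma_{p,t},$$
where $\theta$ is one of the maps above, depending on $p$, and $\gamma_{p,t}$ does not depend on the data.

**Relay 3** sets $x_{p,t}=0$ if $t$ lies in block 0, or if $t$ or $\theta^{-1}(t)$ is bad. It fills every other $x_{p,t}$ with two data bits, and sets
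$$y_{p,t}(\beta)=x_{p,\theta(t)}(\beta+\gamma_{p,t}).$$
Then
$$\eta_{p,t}=\xi_{p,\theta(t)}.\tag{3}$$
In a bad slot all tables vanish. There, relay 2 substitutes a legal letter with the same $\rho$, which leaves $Y_4$ unchanged.

**The destination** knows that $\xi=0$ in block 0. In later blocks it obtains $\xi$ from the preceding block by (3). So it keeps every slot open with positive delay. At the end of the frame it knows $\mathbf r,\mathbf z,\mathbf z'$, hence all $u_{p,t}$, and it recovers each $x_{p,t}$ from $(\xi_{p,t},\zeta_{p,t})$.

The source delivers the data for each frame during the preceding frame. In the initial frame all tables are zero. Over many frames this achieves the rate $\ell+2P(1-2\epsilon-1/J)$. Hence $C_+=R$.

### C. Converse

Call a set $\mathcal F\subseteq\mathcal A^n$ *$\Lambda$-expanding* if $n\ge\Lambda$, $|\rho(\mathcal F)|\ge2^{(\ell-1/\Lambda)n}$, and
$$d\big(v(\mathbf a),v(\tilde{\mathbf a})\big)\ge d\big(u(\mathbf a),u(\tilde{\mathbf a})\big)-n/\Lambda\qquad\text{for all }\mathbf a,\tilde{\mathbf a}\in\mathcal F.\tag{4}$$
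Denote the two distances in (4) by $D_v$ and $D_u$. Lemmas 3 and 5 below complete the proof of Proposition 2.

**Lemma 3.** *If $\mathcal N(\mathcal T,\Lambda)$ has $C_+=R$, then a $\Lambda$-expanding set exists.*

*Proof.* Fix $\Lambda$, and take positive-delay codes of length $n\to\infty$ that decode at least $2^{Rn-o(n)}$ messages correctly. Associate with each such message the pair $(\mathbf m,\mathbf m')=(Y_2^n,Y_3^n)$. The letters $\mathbf a(\mathbf m)$ depend only on $\mathbf m$, and the tables depend only on $\mathbf m'$. So the pair determines $Y_4^n$. Distinct messages give distinct sequences $Y_4^n$, and hence distinct pairs.

*Step 1: few slots are closed.* Whether slot $t$ is closed is determined by the first $t-1$ symbols of the pair. A pair is therefore determined by the list of its symbols in open slots. At most $2^{R(1-\delta)n+1}$ pairs can have $\delta n$ or more closed slots.

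Let $\delta\to0$ slowly and discard these pairs. The remaining pairs are the edges of a bipartite graph between $\mathbb F_2^{\ell n}$ and $\mathbb F_2^{2Pn}$, of density $2^{-o(n)}$.

The *record* of an edge is its set of closed slots, together with the values of $\xi$ in them. There are $2^{o(n)}$ possible records. Given the record, $\xi_t$ is a function of $Y_4^{t-1}$, since $\xi_t=X_{4,t}$ in an open slot.

*Step 2: many common neighbors.* We use dependent random choice [20]. Put $\epsilon=1/(2\Lambda)$ and fix an integer $\nu\ge2\ell/\epsilon$. Choose $\nu$ independent uniform vertices of $\mathbb F_2^{2Pn}$.

By convexity, their common neighborhood has expected size $2^{\ell n-o(n)}$. Consider the ordered pairs of its vertices, possibly equal, that have fewer than $2^{(2P-\epsilon)n}$ common neighbors. Their expected number is at most $2^{2\ell n-\epsilon\nu n}\le1$. Delete one vertex from each such pair.

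For some choice, this leaves a set $\mathcal M\subseteq\mathbb F_2^{\ell n}$ of size $2^{\ell n-o(n)}$ in which any two vertices, possibly equal, have at least $2^{(2P-\epsilon)n}$ common neighbors. Let $\mathcal F=\mathbf a(\mathcal M)$.

*Step 3: the size of $\rho(\mathcal F)$.* The edges meeting $\mathcal M$ give at least $|\mathcal M|\,2^{(2P-\epsilon)n}$ distinct sequences $Y_4^n$. Each is determined by $\rho(\mathbf a)$, the $2Pn$ bits of $(\boldsymbol\zeta,\boldsymbol\eta)$, and the record. Hence
$$|\rho(\mathcal F)|\ge2^{(\ell-\epsilon)n-o(n)}.$$

*Step 4: expansion.* Fix $\mathbf m,\tilde{\mathbf m}\in\mathcal M$. A common neighbor $\mathbf m'$ gives two runs of the code that use the same tables, and either run's output determines $\mathbf m'$. We describe both outputs slot by slot, given the two records. Tildes refer to the second run.

The values of $\rho$ are fixed, and $\xi_t,\tilde\xi_t$ are determined by the past outputs. For each $p$ there are two further costs:

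- If $u_{p,t}\ne\tilde u_{p,t}$, then $\zeta_{p,t}=\tilde\xi_{p,t}$ and $\tilde\zeta_{p,t}=\xi_{p,t}$, which costs nothing. Otherwise $\zeta_{p,t}=\tilde\zeta_{p,t}$, which costs one bit.
- The pair $(\eta_{p,t},\tilde\eta_{p,t})$ costs one bit if $v_{p,t}=\tilde v_{p,t}$, and two bits otherwise.

So there are at most $2^{2Pn-D_u+D_v+o(n)}$ common neighbors. Step 2 gives $D_v\ge D_u-\epsilon n-o(n)$, uniformly in $\mathbf m,\tilde{\mathbf m}$. Thus $\mathcal F$ is $\Lambda$-expanding for large $n$. ∎

The next lemma is proved in Appendix C. Aaronson and Nguyen [21] obtained a related statement for exact isometries on polynomially dense sets.

**Lemma 4.** *Along a sequence $n\to\infty$, let $U,V$ be random elements of $\mathbb F_2^n$ with $H(U)=n-o(n)$. Suppose that*
$$d(\mathbf v,\tilde{\mathbf v})\ge d(\mathbf u,\tilde{\mathbf u})-o(n)$$
*uniformly over all $(\mathbf u,\mathbf v)$ and $(\tilde{\mathbf u},\tilde{\mathbf v})$ in the support of $(U,V)$. Then there are isometries $\tau$ with $\Pr\{V=\tau(U)\}\ge2^{-o(n)}$.*

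**Lemma 5.** *If a $\Lambda$-expanding set exists for every $\Lambda$, then $\operatorname{val}(\mathcal T)=1$.*

*Proof.* Choose such a set for each $\Lambda$, and thin it so that $\rho$ is injective on it. Asymptotic notation now refers to $\Lambda\to\infty$, with $n=n(\Lambda)$. The quantities $\mathcal A$, $\ell$ and $Q$ stay fixed.

Call a subset *large* if it has $2^{\ell n-o(n)}$ elements. Under the uniform distribution on a large subset, any $j$ of the $\ell$ binary sequences in $\rho(\mathbf a)$ have joint entropy $jn-o(n)$.

*Step 1: isometries.* We find isometries $\tau_1,\dots,\tau_Q$ and a large subset on which
$$v^{(i)}(\mathbf a)=\tau_i\big(u^{(i)}(\mathbf a)\big)\qquad\text{for all }i\in[Q].\tag{5}$$
Suppose (5) holds on a large subset for all indices below $i$. Those pairs contribute equally to $D_u$ and $D_v$. The pairs after $i$ have total multiplicity at most $Q\Lambda^{Q-i-1}$. Dividing (4) by $\Lambda^{Q-i}$ gives
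$$d\big(v^{(i)}(\mathbf a),v^{(i)}(\tilde{\mathbf a})\big)\ge d\big(u^{(i)}(\mathbf a),u^{(i)}(\tilde{\mathbf a})\big)-(Q+1)n/\Lambda .$$

Let $\mathbf a$ be uniform on this subset. We check that $H(u^{(i)}(\mathbf a))=n-o(n)$. For a pair of type 1, 2 or 3, the earlier identities show that $u^{(i)}(\mathbf a)$ is an isometric image of one of the sequences in $\rho(\mathbf a)$. For type 4, they show that $\mathbf s_w^j$ is a function of $\mathbf r$. Then $(\mathbf r,\mathbf z,u^{(i)}(\mathbf a))$ determines $\rho(\mathbf a)$, which gives the same bound.

Lemma 4 now provides $\tau_i$ and a large subset on which (5) also holds for $i$. After $Q$ steps we reach a large set $\mathcal F^*$ satisfying all of (5). From now on $\mathbf a$ is uniform on $\mathcal F^*$.

*Step 2: one permutation per generator.* Define $\pi_g$ by the identity $\mathbf z_g=\mathbf z\circ\pi_g+\boldsymbol\gamma_1$ from (5). Fix $w,g,j$ and put $\mathbf f=\mathbf s_w^j$. Write the other relevant identities as
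$$\mathbf s_{wg}^j=\mathbf f\circ\pi+\boldsymbol\gamma,\qquad\mathbf z'_g=\mathbf z'\circ\pi_2+\boldsymbol\gamma_2,\qquad\mathbf s^j_{wg}\mathbf z_g+\mathbf z'_g=(\mathbf f\mathbf z+\mathbf z')\circ\pi_3+\boldsymbol\gamma_3 .$$
Thus, on $\mathcal F^*$, for every $t\in[n]$,
$$(f_{\pi(t)}+\gamma_t)(z_{\pi_g(t)}+\gamma_{1,t})+z'_{\pi_2(t)}+\gamma_{2,t}=f_{\pi_3(t)}z_{\pi_3(t)}+z'_{\pi_3(t)}+\gamma_{3,t}.\tag{6}$$

The triple $(\mathbf f,\mathbf z,\mathbf z')$ has entropy $3n-o(n)$, and each of its bits occurs in at most two of these equations. By (1), uniform independent bits violate only $o(n)$ of the equations in expectation.

A nonzero multilinear polynomial of degree at most two over $\mathbb F_2$ is nonzero with probability at least $1/4$. Hence (6) is a polynomial identity for all but $o(n)$ values of $t$. For such $t$, the quadratic terms give $\pi(t)=\pi_3(t)=\pi_g(t)$, and the coefficient of $z_{\pi_g(t)}$ gives $\gamma_t=0$.

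So $s_{wg,t}=s_{w,\pi_g(t)}$ outside a fixed set of $o(n)$ positions. By induction on $|w|$, there is a set $E\subseteq[n]$ of size $o(n)$ such that
$$s_{w,t}=s_{\varnothing,\pi_w(t)}\qquad\text{for all }\mathbf a\in\mathcal F^*,\ w\in\Sigma^L,\ t\notin E.\tag{7}$$

*Step 3: almost all points pass.* Let $\hat{\mathbf s}$ consist of the first $\kappa$ coordinates of $\mathbf s_\varnothing$. It has entropy $\kappa n-o(n)$. By (1), it can be coupled with a uniform $Z\in(\mathbb F_2^\kappa)^n$ so that $\mathbb E\,d(\hat{\mathbf s},Z)=o(n)$.

Suppose $t\notin E$ fails the test under $(\pi_g)$. The letter in slot $t$ is legal, so the level sets of $w\mapsto s_{w,t}$ differ from those of $w\mapsto\pi_w(t)$. By (7), $\hat{\mathbf s}$ must then take the same value at two distinct points among the $\pi_w(t)$, $w\in\Sigma^L$.

For $Z$, such a coincidence has probability at most $\binom{|\Sigma|^L}{2}2^{-\kappa}\le1/2$. So with probability at least $1/2$, the sequences $\hat{\mathbf s}$ and $Z$ differ at one of the points $\pi_w(t)$. Summing over $t$, the number of failing points is at most
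$$|E|+2|\Sigma|^L\,\mathbb E\,d(\hat{\mathbf s},Z)=o(n).$$
Hence $\operatorname{val}(\mathcal T)=1$. ∎

### D. Proof of Theorem 3

**(a)** Label the source, relay and destination $1,2,3$. El Gamal and Aref [9] proved that a deterministic relay channel has capacity $\max\min\{H(Y_3),H(Y_2,Y_3\mid X_2)\}$. In our model the destination may also transmit, and
$$C_+=\max_{p(x_1,x_2,x_3)}\min\{H(Y_3\mid X_3),\ H(Y_2,Y_3\mid X_2,X_3)\}.$$
The converse is (2). For achievability, let the destination repeat a fixed word whose type approximates $p(x_3)$, and apply [9] to the resulting block channel. The maximum can be approximated by a grid search.

To compute $C$, replace the input of each instantaneous node by a map from its current output to its input, as in [6]. This gives a deterministic network on the same nodes whose positive-delay capacity is $C$.

**(b)** By Proposition 2, $\operatorname{val}(\mathcal T)<1$ exactly when some $\mathcal N(\mathcal T,\Lambda)$ is delay-dependent. Enumerating the delay-dependent networks would therefore contradict Lemma 2.

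Next, operate $\mu$ copies of $\mathcal N(\mathcal T,\Lambda)$ in parallel on the same four nodes. The positive-delay capacity is $\mu C_+$, because one parallel use can be emulated by $\mu$ consecutive uses. Suppose an algorithm estimates it to within one bit. Then $\operatorname{val}(\mathcal T)<1$ exactly when the estimate is below $\mu R-1$ for some $\Lambda$ and $\mu$. This again contradicts Lemma 2. The claim for $C$ follows by merging the two phases, which makes $C=C_+$.

**(c)** Take the $\mu$-fold parallel network and force its nodes to incur a delay, by placing them in $\mathcal S_1\cap\mathcal G_2$. Its capacity is $\mu C_+$.

Make its destination the source of a second network. This is the example of Section I-A, with an added noiseless link of $\mu R-4$ bits from its source to its destination. The second network has capacity $\mu R$. By the cut-set calculation in Theorem 1, its positive-delay capacity $c$ lies in $[\mu R-4,\mu R-1]$.

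The cascade has six nodes. In either delay model, its capacity is the minimum of those of its two parts. Indeed, the shared node can decode and forward. Conversely, that node can reproduce all signals of the second part, and given the message it can simulate the first part.

The cascade is therefore delay-independent exactly when $\mu C_+\le c$. This never happens if $C_+=R$, and it happens for large $\mu$ if $C_+<R$. Enumerating the delay-independent cascades would contradict Lemma 2. ∎

### E. The Interference Channel

**Corollary 2.** *No algorithm, given a two-user deterministic interference channel and an accuracy $\epsilon>0$, computes the maximum of $R_1+2R_2$ over its capacity region to within $\epsilon$.*

*Proof.* Let user 1 send $(a,e)\in\mathcal A\times\mathbb F_2^P$, and let user 2 send tables $b$. The receivers hear
$$Y_1=(\rho(a),\ \eta,\ \xi+e),\qquad Y_2=(a,\ \zeta,\ \eta).$$
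If $\operatorname{val}(\mathcal T)=1$, use the frames of Section VI-B, with $e$ carrying additional data. Both receivers obtain $\xi$ from $\eta$ by (3). So the rate pair $(\ell+P,2P)$ is achievable, and $R_1+2R_2=\ell+5P$.

For the converse, let $\mathbf A$ be the letter sequence of user 1. It is independent of the tables. For fixed $\mathbf a$, define
$$\Delta(\mathbf a)=2Pn-H(\boldsymbol\zeta,\boldsymbol\eta\mid\mathbf A=\mathbf a)+H(\boldsymbol\xi\mid\boldsymbol\eta,\mathbf A=\mathbf a)\ \ge0.$$
Fano's inequality gives, up to $o(n)$,
$$nR_1\le H(\rho(\mathbf A))+2Pn-H(\boldsymbol\xi,\boldsymbol\eta\mid\mathbf A),$$
$$nR_2\le H(\boldsymbol\zeta,\boldsymbol\eta\mid\mathbf A)\le Pn+H(\boldsymbol\eta\mid\mathbf A).$$
Adding the bound on $R_1$ and both bounds on $R_2$ yields
$$n(R_1+2R_2)\le H(\rho(\mathbf A))+5Pn-\mathbb E\,\Delta(\mathbf A)+o(n).$$
Thus the maximum is at most $\ell+5P$.

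If equality holds, then $H(\rho(\mathbf A))=\ell n-o(n)$ and $\mathbb E\,\Delta(\mathbf A)=o(n)$. The set $\mathcal F=\{\mathbf a:\Delta(\mathbf a)\le n/(2\Lambda)\}$ has probability $1-o(1)$, so $|\rho(\mathcal F)|=2^{\ell n-o(n)}$.

Evaluate the same random tables at $\mathbf a,\tilde{\mathbf a}\in\mathcal F$. Then $D_u$ of the bits of $\boldsymbol\zeta$ are bits of $\tilde{\boldsymbol\xi}$, and $(\boldsymbol\eta,\tilde{\boldsymbol\eta})$ is described by $Pn+D_v$ bits. Hence
$$2Pn-\Delta(\mathbf a)\le H(\boldsymbol\zeta,\boldsymbol\eta)\le(Pn-D_u)+(Pn+D_v)+\Delta(\tilde{\mathbf a}).$$
So $\mathcal F$ is $\Lambda$-expanding for large $n$.

By Lemma 5, $\operatorname{val}(\mathcal T)<1$ exactly when the maximum is below $\ell+5P$ for some $\Lambda$. An approximation algorithm would enumerate these tests, contrary to Lemma 2. ∎

## VII. Concluding Remarks

The three classes of [1] are delay-independent for a common structural reason, which applies to general subchannels and demands. Outside this criterion, a deterministic network can gain a factor arbitrarily close to $\alpha$, and never more.

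No enumerable list of decidable sufficient conditions can exhaust either category of networks. Also, no capacity formula that can be evaluated numerically covers all four-node deterministic relay networks, or all two-user deterministic interference channels.

We have not determined whether exact delay-independence is decidable for three nodes, or whether six can be lowered to four in Theorem 3(c). Our constructions use unbounded alphabets and say nothing about channels with small fixed alphabets.

## Appendix A: Proof of Lemma 1

Fix $j$, and let $F(x)$ be the set of input tuples $x'$ with $x'_j=x_j$ and $f_j(x')=f_j(x)$. Take $T^c=\{j\}$ in the domination condition. It says that a product distribution $p$ maximizes $H(X_j,Y_j)$ among all distributions with its marginals.

Let $u,u'$ arise from $x,x'$ by exchanging some coordinates. Moving equal masses from $u,u'$ to $x,x'$ preserves the marginals. When $p$ has full support, the derivative in this direction must vanish, so
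$$p(F(x))\,p(F(x'))=p(F(u))\,p(F(u')).\tag{8}$$
By continuity, (8) holds for every product distribution.

If $F(x)=F(x')$, take $p$ to be the point mass at $x$. Then (8) gives $F(u)=F(x)$. So each set $F(x)$ is a Cartesian product.

Next, write input tuples as $(a,w)$, where $a$ is the $i$th coordinate, and suppose $F(a,w)=F(a',w)$. Apply (8) to $x=(a,w)$, $x'=(a',w')$, $u=(a',w)$ and $u'=(a,w')$. Cancelling gives $p(F(a',w'))=p(F(a,w'))$ for full-support $p$, and hence for point masses. Thus $F(a,w')=F(a',w')$ for every $w'$.

The relation $F(a,w)=F(a',w)$ is therefore an equivalence relation on inputs of node $i$ that does not depend on $w$. Let $g_{ij}(a)$ be the class of $a$. By the product property, $F(x)=F(x')$ exactly when $x_j=x'_j$ and $g_{ij}(x_i)=g_{ij}(x'_i)$ for all $i\ne j$. If $h_i>m_j$, then $f_j$ ignores $x_i$, so there is only one class. ∎

## Appendix B: Proof of Lemma 2

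A *subgroup test* consists of a finite set $S$, a finite set $K$ of words in the free group on $S$, and a family $\mathcal D$ of subsets of $K$. Given permutations $(\sigma_g)_{g\in S}$ of a finite set, a point $k$ passes if $\{w\in K:\sigma_w(k)=k\}\in\mathcal D$. The *sofic value* is the supremum of the passing fraction.

We use the following result.

> **Theorem** ([10], with [11, Theorem 1.1]). There is an algorithm that maps each Turing machine to a subgroup test whose sofic value is 1 if the machine halts, and less than 1 otherwise.

In [10], a test draws one of finitely many such conditions at random. Requiring all conditions of positive probability does not change whether the value is 1.

Given a subgroup test, let $\Sigma=S\cup S^{-1}\cup\{\star\}$, regarded as formal letters. Let $L\ge2$ bound the lengths of the words in $K$, and put $\bar w=\star^{L-|w|}w$. Let $\mathcal P$ consist of the partitions $\sim$ of $\Sigma^L$ such that
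$$\overline{g\star}\sim\overline{\star g}\quad\text{and}\quad\overline{gg^{-1}}\sim\star^L\quad(g\in S),\qquad\{w\in K:\bar w\sim\star^L\}\in\mathcal D .$$
Given $\sigma$, the choice $\pi_\star=\mathrm{id}$, $\pi_{g^{\pm1}}=\sigma_g^{\pm1}$ has the same passing points.

Conversely, suppose a fraction $1-\epsilon$ of the points pass under $\pi$. Write $\approx$ for agreement outside a fraction $O(\epsilon)$ of the points, with constants depending only on the test. Then $\pi_g\pi_\star\approx\pi_\star\pi_g$ and $\pi_g\pi_{g^{-1}}\approx\pi_\star^2$. With $\sigma_g=\pi_\star^{-1}\pi_g$, it follows that $\pi_{\bar w}\approx\pi_\star^L\sigma_w$ for each $w\in K$. So a fraction $1-O(\epsilon)$ of the points pass under $\sigma$.

Thus one value equals 1 exactly when the other does. If $\mathcal P$ is empty, the value is 0, and this case can be recognized directly. Enumerating the tests of value less than 1 would therefore enumerate the nonhalting Turing machines, which is impossible. ∎

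## Appendix C: Proof of Lemma 4

For a real function $f$ on $\mathbb F_2^n$, let $f^{=1}$ be the degree-one part of its Fourier expansion. We use the Friedgut–Kalai–Naor theorem [19]: if $g$ takes values $\pm1$ and $\|g^{=1}\|_2^2\ge1-\delta$, then $g$ differs from some function $\pm(-1)^{z_i}$ with probability $O(\delta)$. The implied constant is absolute.

By (1), couple $(U,V)$ with a uniform $Z$ so that $\mathbb E\,d(U,Z)=o(n)$. Let $(Z,\tilde Z)$ be any pair with uniform marginals. Draw $(U,V)$ and $(\tilde U,\tilde V)$ conditionally independently, using this coupling. The hypothesis gives
$$\mathbb E\,d(V,\tilde V)\ge\mathbb E\,d(Z,\tilde Z)-o(n).\tag{9}$$

Put $f_t(z)=\mathbb E[(-1)^{V_t}\mid Z=z]$ and $\delta_t=1-\|f_t^{=1}\|_2^2$. Obtain $\tilde Z$ from $Z$ by flipping each bit independently with probability $3/4$. Then
$$\mathbb E[f_t(Z)f_t(\tilde Z)]=\sum_{I\subseteq[n]}\left(-\tfrac12\right)^{|I|}\hat f_t(I)^2\ \ge\ -\tfrac12+\tfrac38\,\delta_t .$$
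The left sides sum to $n-2\,\mathbb E\,d(V,\tilde V)$, which is at most $-n/2+o(n)$ by (9). Hence $\sum_t\delta_t=o(n)$.

We also have $\mathbb E\big((-1)^{V_t}-f_t^{=1}(Z)\big)^2=\delta_t$. Let $g_t$ be the sign of $f_t^{=1}$, with ties broken arbitrarily. Since $g_t$ is the nearest $\pm1$ value to $f_t^{=1}$,
$$\|g_t-f_t^{=1}\|_2^2\le\delta_t,\qquad\Pr\{(-1)^{V_t}\ne g_t(Z)\}\le\delta_t .$$
The first inequality implies $\|g_t^{=1}\|_2^2\ge1-\delta_t$. The Friedgut–Kalai–Naor theorem now gives a map $\pi:[n]\to[n]$ and a vector $\boldsymbol\gamma$ with
$$\mathbb E\,d(V,\ Z\circ\pi+\boldsymbol\gamma)=o(n).$$

Next obtain $\tilde Z$ by flipping exactly the bits outside the image of $\pi$. Then $\mathbb E\,d(V,\tilde V)=o(n)$, so (9) shows that the image misses only $o(n)$ points. Changing $o(n)$ values makes $\pi$ a permutation, and then $\mathbb E\,d(V,U\circ\pi+\boldsymbol\gamma)=o(n)$.

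With probability at least $1/2$, the vector $V+U\circ\pi$ lies in a fixed Hamming ball of radius $o(n)$. This ball has $2^{o(n)}$ points, so one of them, say $\boldsymbol\gamma'$, has probability $2^{-o(n)}$. Take $\tau(\mathbf u)=\mathbf u\circ\pi+\boldsymbol\gamma'$. ∎
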